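# Unbounded multiplicities for Spin(n) and SU(n), and a dichotomy for SU(3)

Claude

*Autonomous unpublished manuscript*

## Contents

1. Introduction
2. Notation and preliminaries
3. Construction of cusp forms of large multiplicity
4. Applications

## 1. Introduction

Let $G$ be a semisimple group over a number field $F$ with adele ring $\mathbb{A}$. Its space of cusp forms decomposes as

$$L^2_0(G(F)\backslash G(\mathbb{A}))=\widehat{\bigoplus}_\sigma\; m(\sigma)\,\sigma ,$$

where $\sigma$ runs over the irreducible unitary representations of $G(\mathbb{A})$ and each $m(\sigma)$ is finite. When $m(\sigma)>1$, there are independent spaces of cusp forms which no local invariant can tell apart, at any place.

For $\mathrm{SL}(2)$ one has $m(\sigma)\le 1$, by the work of Labesse and Langlands ([LL]) and of Ramakrishnan ([Ra]). Blasius ([B]) showed that this fails for $\mathrm{SL}(n)$, $n\geq 3$, and Lapid ([Lap]) conjectured a bound depending only on $n$. Takanashi ([Ta]) has just proved this conjecture for $n=3$, with the bound $2$. For the quasi-split symplectic, special orthogonal and unitary groups, the multiplicities are described by the theorems of Arthur ([A2]) and Mok ([M]). In the opposite direction, Gan, Gurevich and Jiang ([GGJ]) found nontempered cusp forms of arbitrarily large multiplicity on the exceptional group $G_2$.

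One is thus led to ask for which $G$ and $F$ the numbers $m(\sigma)$ are *bounded* (see [Ta, §1.2]). To our knowledge, no group of classical type was known for which they are not. Our first result (Theorem U, §3) is that they are unbounded, over every number field, for every simply connected group of type $B_n$ with $n\ge3$ or $D_n$ with $n\ge4$. In particular this holds for $\mathrm{Spin}(n)$ as soon as $n\geq7$. It also holds for every outer form of $\mathrm{SL}(n)$, $n\ge3$, under a condition on roots of unity. That condition is automatic if $n$ is even, or if the quadratic extension defining the outer form is a CM extension. So the analog of Lapid's conjecture for $\mathrm{SU}(n)$ is false. For example, over any imaginary quadratic field there are holomorphic Picard modular cusp forms on $\mathrm{SU}(2,1)$ whose multiplicity is divisible by any given power of $3$ (Corollary 4.1.1).

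The condition on roots of unity cannot be dropped. Our second result (Theorem 4.2.1) says that, for a Hermitian space $V$ of dimension three,

$$\mathrm{SU}(V)\ \text{has bounded multiplicities}\iff \sqrt{-3}\in F .$$

Boundedness therefore depends on the arithmetic of $F$, and not only on the type of the group.

Here is the idea behind Theorem U. The conjectural multiplicity formula of [LL] and [K1] gives a member of a stable tempered packet a multiplicity proportional to $\prod_v\dim\rho_v$, where $\rho_v$ is an irreducible representation of a local component group. One should thus look for nonabelian component groups at infinitely many places. Local phenomena of this kind were found for special unitary groups in an even number of variables by Keys ([Ke]) and by Adler and Prasad ([AP]). Our local examples are relatives of the one in [AP].

*Two obstacles* separate this heuristic from a proof. The *first* is that the multiplicity formula is not available for the groups at hand, and its constant of proportionality is out of reach even for $\mathrm{SL}(4)$. We avoid it by computing only the *ratio* of two multiplicities. If a Steinberg component is imposed at one place, the trace formula is stable, by an argument of Kottwitz ([K3]). It is then enough to find two local representations whose matrix coefficients have proportional stable orbital integrals. The *second* obstacle is that such representations come from characters of tori which are not in general position. We therefore pass to a group with connected center, where they are in general position and the character identities of Kaletha ([Ka]) apply, and then restrict. The whole problem becomes a question about the coroot lattice, which is settled by hand.

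Theorem U uses no endoscopic classification and no twisted trace formula. The boundedness half of Theorem 4.2.1 uses Rogawski's classification for $\mathrm{U}(3)$ and the preprint [Ta]. We prove nothing new about type $C_n$ or about inner forms of $\mathrm{SL}(n)$. Apart from the groups $\mathrm{SU}(V)$ with $\dim V=3$, we also leave open the outer forms for which the condition on roots of unity fails.

## 2. Notation and preliminaries

2.1. Throughout, $G$ is absolutely almost simple and *simply connected*. Over a number field $F$, a *cuspidal representation* is an irreducible unitary representation $\sigma=\otimes_v\sigma_v$ of $G(\mathbb{A})$ with $m(\sigma)>0$. We write $q_v$ for the norm of a finite place $v$, and we use Tamagawa measures on adelic groups.

Now let $G$ be defined over a $p$-adic field $k$. Centralizers of semisimple elements are connected, and $H^1(k,G)$ is trivial. Two semisimple elements of $G(k)$ are *stably conjugate* if they are conjugate over $\overline{k}$. For a class function $\Theta$ and a regular semisimple element $\gamma$, put

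$$\Theta^{\mathrm{st}}(\gamma)=\sum_{\gamma'}\Theta(\gamma'),$$

where $\gamma'$ runs over the conjugacy classes in the stable class of $\gamma$. For $f\in C_c^\infty(G(k))$ and *any* semisimple $\gamma$, the stable orbital integral is

$$SO_\gamma(f)=\sum_{\gamma'}\epsilon(G_{\gamma'})\,O_{\gamma'}(f).$$

Here $\epsilon$ is the Kottwitz sign, and the centralizers carry compatible measures. The same definition is used at archimedean places.

If $\tau$ is an irreducible supercuspidal representation of $G(k)$, we denote its character by $\Theta_\tau$. We put $f_\tau(g)=d(\tau)\overline{\langle\tau(g)\xi,\xi\rangle}$, where $\xi$ is a smooth unit vector and $d(\tau)$ is the formal degree. Then $f_\tau(1)\neq0$, and $f_\tau$ has trace $1$ on $\tau$ and trace $0$ on every other irreducible representation.

LEMMA 2.1.1. *Let $\tau,\tau^0$ be irreducible supercuspidal representations and $e$ an integer, with $\Theta_\tau^{\mathrm{st}}=e\,\Theta_{\tau^0}^{\mathrm{st}}$ on the regular elliptic set. Then $SO_\gamma(f_\tau)=e\,SO_\gamma(f_{\tau^0})$ for every semisimple $\gamma$.*

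*Proof.* Let $\gamma$ be regular. By Harish-Chandra ([HC]), $O_\gamma(f_\tau)=0$ if $\gamma$ is not elliptic. If $\gamma$ is elliptic and its centralizer is given volume $1$, then $O_\gamma(f_\tau)=\overline{\Theta_\tau(\gamma)}$. So all the regular stable orbital integrals of $f_\tau-ef_{\tau^0}$ vanish. Since $SO_\gamma$ is a stable distribution for every semisimple $\gamma$ ([K3, §3]), the singular ones vanish too. □

2.2. *The simple stable trace formula.* Let $G$ be defined over $F$, and let $u$ be a finite place at which $G$ splits. Let $f^{EP}_u$ be Kottwitz's Euler–Poincaré function on $G(F_u)$. By [K3, §2], $f_u^{EP}(1)\neq0$, and the trace of $f_u^{EP}$ on an irreducible unitary representation is $1$ for the trivial representation, $\pm1$ for the Steinberg representation $\mathrm{St}_u$, and $0$ otherwise.

THEOREM 2.2.1 (Arthur, Kottwitz). *Let $f=\otimes_vf_v$ lie in the Hecke algebra of $G(\mathbb{A})$. Suppose that $f_u=f_u^{EP}$, and that $f_v=f_\tau$ at some other finite place $v$, with $\tau$ supercuspidal. Then*

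$$\sum_\sigma m(\sigma)\operatorname{tr}\sigma(f)=\sum_\gamma\prod_vSO_\gamma(f_v),$$

*where $\gamma$ runs over the stable classes of elliptic semisimple elements of $G(F)$. The left side converges absolutely. Only a fixed finite set of classes contributes on the right as long as the support of $f$ stays in a fixed compact set.*

This is the formula used in [K3, §§4–5]. We recall why it is stable. Arthur's simple trace formula ([A1, §7]) equates the left side with the elliptic part of the geometric side. By [K2, §9], and because the Tamagawa number of $G$ is $1$, the stable class of an element with centralizer $I$ contributes a sum of $\kappa$-orbital integrals, indexed by $\kappa\in Z(\widehat I)^{\mathrm{Gal}(\overline F/F)}$. The orbital integrals of $f_u^{EP}$ vanish unless the class is elliptic at $u$. In that case every $\kappa\neq1$ defines a nontrivial character of $H^1(F_u,I)$. As $\epsilon(G_{\gamma'})O_{\gamma'}(f_u^{EP})$ is constant on the stable class, only $\kappa=1$ survives.

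By strong approximation, an automorphic representation which is trivial at $u$ is trivial. So if $\tau$ is nontrivial, every $\sigma$ contributing to the left side has $\sigma_u=\mathrm{St}_u$.

2.3. *Packets of depth zero.* Let $k$ be a $p$-adic field with ring of integers $\mathcal{O}$ and residue field $\mathbb{F}_q$. Let $\widetilde G$ be an unramified reductive group over $k$, with connected center $\widetilde Z$ and simply connected derived group. Let $\widetilde S\subset\widetilde G$ be an unramified elliptic maximal torus which extends to a maximal torus of a reductive model of $\widetilde G$ over $\mathcal O$. Let $\widetilde\theta$ be a character of $\widetilde S(k)$ of depth zero, whose restriction to $\widetilde S(\mathcal O)$ has trivial stabilizer in the Weyl group.

Consider the $k$-embeddings $j:\widetilde S\to\widetilde G$ which are conjugate over $\overline k$ to the inclusion $j_0$. Their $\widetilde G(k)$-conjugacy classes are indexed by the finite abelian group

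$$\mathfrak D(\widetilde S)=\ker\,[H^1(k,\widetilde S)\to H^1(k,\widetilde G)].$$

Each $j$ determines a vertex $x=x_j$ of the reduced building. Let $\widetilde G_x$ be the corresponding parahoric subgroup, and $\widetilde{\mathsf G}_x$ its reductive quotient. The reduction $\widetilde{\mathsf S}$ of $\widetilde S$ is an elliptic maximal torus of $\widetilde{\mathsf G}_x$, and we have the irreducible cuspidal Deligne–Lusztig representation $\pm R_{\widetilde{\mathsf S}}^{\widetilde\theta}$ of $\widetilde{\mathsf G}_x(\mathbb F_q)$. The representations

$$\pi_j=\text{c-Ind}_{\widetilde Z(k)\widetilde G_x}^{\widetilde G(k)}\big(\widetilde\theta\otimes\pm R_{\widetilde{\mathsf S}}^{\widetilde\theta}\big),\qquad j\in\mathfrak D(\widetilde S),$$

are irreducible and supercuspidal. They form one of the $L$-packets of DeBacker and Reeder ([DR, §4]).

We say that $p$ is *large* if it exceeds a suitable bound depending only on the root datum of $\widetilde G$ and the ramification index of $k$. Write $\Gamma=\mathrm{Gal}(\overline k/k)$. For any elliptic maximal torus $T$ of $\widetilde G$, Tate–Nakayama duality identifies the dual of $\mathfrak D(T)$ with the quotient of $\widehat T^\Gamma$ by its subgroup of elements central in the dual group.

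THEOREM 2.3.1 (Kaletha [Ka]). *Suppose $p$ is large. Let $\kappa$ be a character of $\mathfrak D(\widetilde S)$, represented by a $\Gamma$-fixed element $s$ of the dual torus, and let $H$ be the associated unramified endoscopic group. There is a stable character $\Theta^H$ on $H(k)$ such that, for all strongly regular $\gamma\in\widetilde G(k)$,*

$$\sum_{j}\kappa(j)\,\Theta_{\pi_j}(\gamma)=\sum_{\gamma_H}\Delta(\gamma_H,\gamma)\,\frac{D(\gamma_H)^2}{D(\gamma)^2}\,\Theta^H(\gamma_H).$$

*Here $\gamma_H$ runs over stable classes, $\Delta$ is a suitably normalized transfer factor, and $D$ denotes the Weyl discriminant factor.*

The endoscopic decomposition of these packets had been obtained earlier by Kazhdan and Varshavsky ([KV]). We need only the following consequence.

COROLLARY 2.3.2. *Suppose $p$ is large and $\gamma\in\widetilde G(k)$ is strongly regular and elliptic. Then the sum of $\Theta_{\pi_j}$ over the $\widetilde G(k)$-classes in the stable class of $\gamma$ is independent of $j$.*

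*Proof.* Let $T$ be the centralizer of $\gamma$, so that these classes $\gamma'$ are indexed by $\mathfrak D(T)$. If $\gamma_H$ is related to $\gamma$, then

$$\Delta(\gamma_H,\gamma')=\Delta(\gamma_H,\gamma)\,\langle\mathrm{inv}(\gamma,\gamma'),s'\rangle^{-1},$$

where $s'\in\widehat T^\Gamma$ is a conjugate of $s$ depending on $\gamma_H$. If $\kappa\ne1$, then $s$ is not central, so $s'$ defines a nontrivial character of $\mathfrak D(T)$. The right side in Theorem 2.3.1 therefore sums to zero over $\gamma'$. Fourier inversion on $\mathfrak D(\widetilde S)$ finishes the proof. □

## 3. Construction of cusp forms of large multiplicity

This chapter is devoted to the proof of our main result.

THEOREM U. *Let $G$ be an absolutely almost simple, simply connected group over a number field $F$, and let $\ell$ be a prime. Assume one of the following:*

(I) *$G$ is of type $B_n$ with $n\ge3$, or of type $D_n$ with $n\geq4$ (any inner or outer form), and $\ell=2$.*

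(II) *$G$ is an outer form of $\mathrm{SL}(n)$, $n\ge3$, which becomes inner over the quadratic extension $E/F$; the prime $\ell$ divides $n$; and*

$$(*)\qquad\text{some element of }\mathrm{Gal}(\overline F/F)\text{ is nontrivial on }E\text{ and acts by inversion on }\mu_\ell .$$

*Then there is a set $\mathcal V$ of finite places of positive density, and for each $v\in\mathcal V$ there are irreducible supercuspidal representations $\tau_v,\tau_v^0$ of $G(F_v)$ and a positive multiple $e_v$ of $\ell$, with the following properties.*

*Comparison. Let $\Sigma\subset\mathcal V$ be finite. Let $\rho$ be an irreducible unitary representation of the group $G(\mathbb{A}^\Sigma)$ of adelic points away from $\Sigma$, which is Steinberg at a finite place where $G$ splits. Then*

$$m(\tau_\Sigma\otimes\rho)=\Big(\prod_{v\in\Sigma}e_v\Big)\,m(\tau^0_\Sigma\otimes\rho),$$

*where $\tau_\Sigma=\otimes_{v\in\Sigma}\tau_v$ and $\tau^0_\Sigma=\otimes_{v\in\Sigma}\tau^0_v$.*

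*Existence. There is a finite set $S_0$ of places such that, for every nonempty finite $\Sigma\subset\mathcal V$ disjoint from $S_0$, both multiplicities are nonzero for some such $\rho$ which is unramified outside $S_0$.*

*In particular, for every $r\geq1$ there is a cuspidal representation of $G(\mathbb{A})$ whose multiplicity is divisible by $\ell^r$.*

Condition $(*)$ always holds for $\ell=2$. It holds for every $\ell$ if some real place of $F$ becomes complex in $E$, as one sees by taking a complex conjugation. For $\ell=3$ it holds if and only if $\sqrt{-3}\notin F$, because a group is never the union of two proper subgroups. Over $\mathbb{Q}$, the only outer forms with $n\geq 3$ that escape the theorem are those where $n$ is a power of a prime $\ell\equiv1\pmod 4$ and $E=\mathbb{Q}(\sqrt\ell)$.

3.1. *A criterion on the coroot lattice.* In this section and the next, $G$ is unramified over a $p$-adic field $k$. Let $Y$ be its coroot lattice, $W$ its Weyl group, and $\vartheta$ the diagram automorphism of $Y$ defined by Frobenius.

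By a *datum* we mean a pair $(\varphi,t)$, where $\varphi\in W\vartheta$ has no nonzero fixed vector in $Y$, and $t:Y\to\mathbb{C}^*$ is a homomorphism such that

$$(3.1.1)\qquad t(\varphi y)^q=t(y)\ \text{ for all }y\in Y,\qquad t(\alpha^\vee)\neq1\ \text{ for every coroot }\alpha^\vee .$$

To a datum we attach the two finite groups

$$\Omega=\{w\in W\mid w\varphi=\varphi w,\ t\circ w=t\},\qquad\Lambda=Y/(1-\varphi)Y .$$

The first acts on the second.

PROPOSITION 3.1.2. *Suppose $p$ is large, and there is a datum for which some $\omega\in\Omega$ of prime order $\ell$ acts nontrivially on $\Lambda$. Then there are irreducible supercuspidal representations $\tau,\tau^0$ of $G(k)$, and a positive multiple $e$ of $\ell$, such that $\Theta_\tau^{\mathrm{st}}=e\,\Theta_{\tau^0}^{\mathrm{st}}$ on the regular elliptic set.*

*Proof.* Fix a reductive model of $G$ over $\mathcal{O}$. Its special fiber has a maximal torus $\mathsf S$ with cocharacter lattice $Y$, on which Frobenius acts by $\varphi$. Lift it to a maximal torus $S$ over $\mathcal{O}$. This torus is anisotropic over $k$. Let $W^\varphi$ be the centralizer of $\varphi$ in $W$. We have $W^\varphi$-equivariant isomorphisms

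$$\mathsf S(\mathbb{F}_q)\simeq Y/(q\varphi-1)Y,\qquad H^1(k,S)\simeq\Lambda ,$$

by [DL, §5] and Tate–Nakayama duality. So (3.1.1) says that $t$ defines a character $\theta$ of $\mathsf S(\mathbb{F}_q)$ which is nonsingular in the sense of [DL]. Its stabilizer in $W^\varphi$ is $\Omega$.

Let $j:S\to G$ be a $k$-embedding conjugate over $\overline k$ to the inclusion $j_0$. Since $H^1(k,G)$ is trivial, such embeddings are classified up to $G(k)$-conjugacy by an invariant $\mathrm{inv}(j)\in\Lambda$, and every value occurs. Let $x=x_j$ be the associated vertex. Its stabilizer in $G(k)$ is the parahoric subgroup $G_x$, because $G$ is simply connected. Using $j$, we regard the Weyl group of $\mathsf S$ in the reductive quotient $\mathsf G_x$ as a subgroup $W_j$ of $W$. Put

$$\Omega_j=\Omega\cap W_j .$$

LEMMA 3.1.3. *We have $\Omega_{j_0}=\Omega$. For every $j$, the group $\Omega_j$ fixes $\mathrm{inv}(j)$.*

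*Proof.* The vertex of $j_0$ is hyperspecial, so $W_{j_0}=W$. For any $j$, an element of $W_j\cap W^\varphi$ has a representative in the parahoric subgroup at $x_j$ over the maximal unramified extension of $k$. By Lang's theorem for the integral points of the torus, it has one in $G(k)$.

For $j=j_0$, this says that every $w\in W^\varphi$ has a representative $\dot w\in G(k)$. If $j=\mathrm{Ad}(g)\circ j_0$, then $j\circ w=\mathrm{Ad}(g\dot w)\circ j_0$, and hence $\mathrm{inv}(j\circ w)=w^{-1}\mathrm{inv}(j)$. For general $j$ and $w\in\Omega_j$, it says that $j\circ w$ is $G(k)$-conjugate to $j$. So $w$ fixes $\mathrm{inv}(j)$. □

Next we enlarge the center. Let $Z$ be the center of $G$, let $T_0$ be a maximal torus in a Borel subgroup over $k$, and put $\widetilde G=(G\times T_0)/Z$, with $Z$ embedded antidiagonally. This is an unramified group with derived group $G$ and connected center $\widetilde Z\simeq T_0$. Put $C=\widetilde G/G$ and $\widetilde S=\widetilde ZS$.

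Extend $\theta$ to $\widetilde{\mathsf S}(\mathbb{F}_q)$, and then to a unitary character $\widetilde\theta$ of $\widetilde S(k)$ of depth zero. The extension to $\widetilde{\mathsf S}(\mathbb{F}_q)$ is still nonsingular. As the center is now connected, it has trivial stabilizer in the Weyl group ([DL, 5.13, 5.16]). So we are in the situation of Section 2.3. Each $j$ extends to $\widetilde S$ and gives a member $\pi_j$ of the packet of $\widetilde\theta$.

The group $\Omega$ is abelian. Indeed, for $w\in\Omega$ the quotient $(\widetilde\theta\circ w)/\widetilde\theta$ is a character of $\widetilde{\mathsf S}(\mathbb{F}_q)/\mathsf S(\mathbb{F}_q)$, on which the Weyl group acts trivially. So $w\mapsto(\widetilde\theta\circ w)/\widetilde\theta$ is a homomorphism to an abelian group, and we have just seen that it is injective.

LEMMA 3.1.4. *There is an integer $N\geq 1$, independent of $j$, such that the restriction of $\pi_j$ to $G(k)$ is a direct sum of $N|\Omega_j|$ irreducible supercuspidal representations.*

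*Proof.* Let $x=x_j$. We have $G(k)\cap\widetilde Z(k)\widetilde G_x=G_x$, and $\pm R_{\widetilde{\mathsf S}}^{\widetilde\theta}$ restricts to $\pm R^\theta_{\mathsf S}$ on $\mathsf G_x(\mathbb{F}_q)$. By Mackey's formula, the restriction of $\pi_j$ is a direct sum of

$$N=[\widetilde G(k):G(k)\widetilde Z(k)\widetilde G_x]$$

conjugates of $\text{c-Ind}_{G_x}^{G(k)}(\pm R_{\mathsf S}^\theta)$. The image of $\widetilde G_x$ in $C(k)$ is compact, and by Lang's theorem it contains the maximal compact subgroup $C(\mathcal{O})$, which is already the image of $j\widetilde S(\mathcal{O})$. So this image is $C(\mathcal O)$, and $N$ does not depend on $j$.

The orthogonality relation [DL, 6.8] gives $\langle R_{\mathsf S}^\theta,R_{\mathsf S}^\theta\rangle=|\Omega_j|$. Now $\pm R_{\mathsf S}^\theta$ is the restriction of an irreducible representation of a connected reductive group with the same derived group as $\mathsf G_x$. By a theorem of Lusztig ([Lu]), such a restriction is multiplicity free. Hence $\pm R_{\mathsf S}^\theta$ has exactly $|\Omega_j|$ irreducible constituents, all cuspidal. Each of them induces to an irreducible supercuspidal representation of $G(k)$ ([MP, Prop. 6.6]). □

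*Proof of Proposition* 3.1.2 (*contd.*). Let $\gamma\in G(k)$ be regular and elliptic, with centralizer $\widetilde T$ in $\widetilde G$. Its stable classes in $G(k)$ and in $\widetilde G(k)$ are the same set. The $\widetilde G(k)$-class of $\gamma$ breaks up into $[\widetilde G(k):G(k)\widetilde T(k)]$ classes under $G(k)$. This number is the index of the image of $\widetilde T(k)$ in $C(k)$, so it depends only on the stable class of $\gamma$. By Corollary 2.3.2, it follows that

$$\Psi(\gamma):=\big(\Theta_{\pi_j}|_{G(k)}\big)^{\mathrm{st}}(\gamma)$$

is independent of $j$.

Let $\tau_j$ be an irreducible constituent of $\pi_j|_{G(k)}$. All the constituents are conjugate under $\widetilde G(k)$, which preserves each stable class. They therefore have the same function $\Theta^{\mathrm{st}}$, and Lemma 3.1.4 gives

$$\Theta_{\tau_j}^{\mathrm{st}}(\gamma)=\frac{\Psi(\gamma)}{N|\Omega_j|}.$$

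Choose $j$ so that $\omega$ moves $\mathrm{inv}(j)$, and put $\tau=\tau_j$ and $\tau^0=\tau_{j_0}$. By Lemma 3.1.3, the desired identity holds with $e=[\Omega:\Omega_j]$, and $\omega\notin\Omega_j$. Thus $\omega$ has order $\ell$ in the abelian group $\Omega/\Omega_j$, and $\ell$ divides $e$. □

3.2. *The classical root systems.* We realize $Y$ in $\mathbb{Z}^n$, with standard basis $\varepsilon_1,\dots,\varepsilon_n$. A vector $(t_1,\dots,t_n)\in(\mathbb{C}^*)^n$ stands for the character $t(y)=\prod_it_i^{y_i}$.

PROPOSITION 3.2.1. *If $q$ is odd and sufficiently large in terms of $n$, a datum as in Proposition* 3.1.2 *exists in each of the following cases:*

(A) *$G$ is the unramified group $\mathrm{SU}(n)$, $n\ge3$, and $\ell$ divides both $n$ and $q+1$.*

(B) *$G$ is split of type $B_n$, $n\ge3$, and $\ell=2$.*

(D) *$G$ is split of type $D_n$, $n\ge4$, and $\ell=2$.*

*Proof.* (A) Here $Y=\{y\mid\sum y_i=0\}$, the coroots are the $\varepsilon_a-\varepsilon_b$, and $-1\in W\vartheta$. Take $\varphi=-1$, so that $\Lambda=Y/2Y$. Choose distinct $t_1,\dots,t_n\in\mu_{q+1}$ which form a union of cosets of $\mu_\ell$. Then (3.1.1) holds.

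Let $\zeta$ generate $\mu_\ell$, and define the permutation $\omega$ by $t_{\omega(i)}=\zeta t_i$. It has order $\ell$ and no fixed point. Since $t(\omega y)=\zeta^{\sum y_i}t(y)=t(y)$, it lies in $\Omega$. As $n\ge3$, we can choose indices $a,b$ with $b\notin\{a,\omega(a)\}$. For $y=\varepsilon_a-\varepsilon_b$, the coordinate of $\omega y-y$ at $\omega(a)$ is $1$. So $\omega y-y\notin2Y$.

(B) Here $Y=\{y\mid\sum y_i\text{ is even}\}$, and the coroots are $\pm\varepsilon_a\pm\varepsilon_b$ $(a\ne b)$ and $\pm2\varepsilon_a$. Again take $\varphi=-1$. Put $h=\lfloor n/2\rfloor$ and $\eta=(\sqrt{-1})^{q+1}\in\{\pm1\}$. Choose solutions $z_1,\dots,z_h$ of $z^{q+1}=\eta$ such that the $4h$ numbers $\pm z_i^{\pm1}$ are distinct. This forces $z_i^4\neq1$. Put

$$t=(z_1,-z_1,\dots,z_h,-z_h)\quad\text{or}\quad t=(z_1,-z_1,\dots,z_h,-z_h,\sqrt{-1}),$$

according as $n$ is even or odd. Then $t(y)^{q+1}=\eta^{\sum y_i}=1$ on $Y$, and $t$ is nontrivial on every coroot.

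Let $\omega$ interchange $\varepsilon_{2i-1}$ and $\varepsilon_{2i}$ for $i\le h$, and negate $\varepsilon_n$ if $n$ is odd. Then $t(\omega y)=(-1)^{\sum y_i}t(y)=t(y)$, so $\omega$ is an involution in $\Omega$. For $y=\varepsilon_1+\varepsilon_3$, the first coordinate of $y-\omega y$ is $1$. So $y-\omega y\notin2Y$.

(D) The lattice $Y$ is as in (B), and the coroots are $\pm\varepsilon_a\pm\varepsilon_b$ $(a\ne b)$. If $n$ is even, take $\varphi=-1$. If $n$ is odd, let $\varphi$ negate $\varepsilon_1,\dots,\varepsilon_{n-2}$, and put $\varphi\varepsilon_{n-1}=\varepsilon_n$ and $\varphi\varepsilon_n=-\varepsilon_{n-1}$. In both cases $\varphi$ involves an even number of sign changes, so it lies in $W$, and it has no nonzero fixed vector.

Take $t_1=1$ and $t_2=-1$. If $n$ is odd, take $(t_{n-1},t_n)=(z^q,z)$ with $z$ of order $q^2+1$. Choose the remaining $t_i$ in $\mu_{q+1}$ so that $t_a\neq t_b^{\pm1}$ whenever $a\ne b$. Then (3.1.1) holds.

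The involution $\omega$ which negates $\varepsilon_1$ and $\varepsilon_2$ lies in $\Omega$. For $y=\varepsilon_1+\varepsilon_3$ we have

$$y-\omega y=2\varepsilon_1=(1-\varphi)\varepsilon_1 .$$

Since $1-\varphi$ is injective on $\mathbb{Q}^n$ and $\varepsilon_1\notin Y$, this vector is not in $(1-\varphi)Y$. □

*Remark* 3.2.2. The criterion never applies to $\mathrm{SL}(n)$ or $\mathrm{Sp}(2n)$. For $\mathrm{SL}(n)$, the element $\varphi$ is an $n$-cycle, and it generates its own centralizer. For $\mathrm{Sp}(2n)$ we have $Y=\mathbb{Z}^n$, and a nontrivial element of $\Omega$ negates a single basis vector, which $\varphi$ also negates. In both cases $\Omega$ acts trivially on $\Lambda$.

3.3. *Comparison of multiplicities.* We return to the setting of Theorem U.

In case (I), let $\mathcal V$ be the set of finite places at which $G$ splits. In case (II), let it be the set of places $v$ which are inert in $E$ and satisfy $q_v\equiv-1\pmod\ell$. Since $G$ is unramified almost everywhere, the Tchebotarev theorem shows that $\mathcal V$ has positive density; in case (II) this is where $(*)$ is used.

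After removing finitely many places from $\mathcal V$, Propositions 3.1.2 and 3.2.1 apply at every $v\in\mathcal V$. They provide $\tau_v$, $\tau_v^0$ and $e_v$.

Let $\Sigma\subset\mathcal V$ be finite and nonempty, and put $e_\Sigma=\prod_{v\in\Sigma}e_v$. Let $u\notin\Sigma$ be a finite place where $G$ splits. For a factorizable function $f'$ in the Hecke algebra away from $\Sigma\cup\{u\}$, set

$$(3.3.1)\qquad f=\Big(\bigotimes_{v\in\Sigma}f_{\tau_v}\Big)\otimes f_u^{EP}\otimes f',\qquad f^0=\Big(\bigotimes_{v\in\Sigma}f_{\tau^0_v}\Big)\otimes f_u^{EP}\otimes f'.$$

Theorem 2.2.1 applies to both functions. By Lemma 2.1.1, each geometric term for $f$ is $e_\Sigma$ times the corresponding term for $f^0$. On the spectral sides, only representations with $\sigma_u=\mathrm{St}_u$ contribute. Hence

$$\sum_{\rho'}\Big(m(\tau_\Sigma\otimes\mathrm{St}_u\otimes\rho')-e_\Sigma\,m(\tau^0_\Sigma\otimes\mathrm{St}_u\otimes\rho')\Big)\operatorname{tr}\rho'(f')=0,$$

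where $\rho'$ runs over the irreducible unitary representations of $G(\mathbb{A}^{\Sigma\cup\{u\}})$. The sum converges absolutely, and $f'$ is arbitrary. By the linear independence of characters ([LL, Lemma 6.1]), every coefficient is zero. This proves the comparison.

3.4. *Existence.* Fix a finite place $u$ where $G$ splits, and a second finite place $u'$. Let $S_0$ consist of $u$, $u'$, the archimedean places, and the finitely many places where a fixed integral model of $G$ is not reductive. Let $\Sigma\subset\mathcal V$ be finite, nonempty and disjoint from $S_0$.

We choose $f'$ in (3.3.1) as follows.

- At infinity, take any $f_\infty$ in the Hecke algebra with $f_\infty(1)\neq0$.
- Outside $S_0\cup\Sigma$, take the unit of the spherical Hecke algebra.
- At the finite places of $S_0$ other than $u$ and $u'$, take the characteristic function of any compact open subgroup.
- At $u'$, take the characteristic function of $K_i$, where $K_1\supset K_2\supset\cdots$ is a basis of compact open subgroups of $G(F_{u'})$.

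As $i$ varies, the support of $f^0$ stays in a fixed compact set. So only a fixed finite set of stable classes $\gamma$ can contribute to Theorem 2.2.1. If $\gamma\neq1$, its stable class in $G(F_{u'})$ is closed and does not contain $1$, so it misses $K_i$ for large $i$. For such $i$ we obtain

$$\sum_\sigma m(\sigma)\operatorname{tr}\sigma(f^0)=f^0(1)\neq0 .$$

There is therefore a cuspidal representation $\tau^0_\Sigma\otimes\rho$, with $\rho$ unramified outside $S_0$, such that

$$(3.4.1)\qquad\rho_u=\mathrm{St}_u\quad\text{and}\quad\operatorname{tr}\rho_\infty(f_\infty)\neq0 .$$

By the comparison, $m(\tau_\Sigma\otimes\rho)$ is a positive multiple of $e_\Sigma$, hence of $\ell^{|\Sigma|}$. Since $\mathcal V$ is infinite, Theorem U follows. □

## 4. Applications

4.1. *Cusp forms of fixed weight.* The freedom in the choice of $f_\infty$ lets us prescribe the archimedean component.

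COROLLARY 4.1.1. *Let $G$ and $\ell$ be as in Theorem* U. *Suppose that $G(F\otimes\mathbb{R})$ has a discrete series representation $\delta$ whose infinitesimal character is that of a finite-dimensional representation with regular highest weight. Then for every $r$ there is a cuspidal $\sigma$ with $\sigma_\infty\simeq\delta$ and $\ell^r\mid m(\sigma)$.*

*In particular, if $E$ is an imaginary quadratic field and $G=\mathrm{SU}(2,1)$ is the associated quasi-split group over $\mathbb{Q}$, then there are holomorphic cuspidal representations of one fixed weight whose multiplicities are divisible by arbitrarily high powers of $3$.*

*Proof.* In Section 3.4, take $f_\infty$ to be a pseudo-coefficient of $\delta$ ([CD]). By the Plancherel formula, $f_\infty(1)$ is the formal degree of $\delta$, so it is nonzero. By (3.4.1), the unitary representation $\rho_\infty$ has the same infinitesimal character as $\delta$. It is then cohomological by [SR]. Since the highest weight is regular, it belongs to the discrete series by [VZ]. So (3.4.1) forces $\rho_\infty\simeq\delta$. For the last assertion, take $\delta$ holomorphic and $\ell=3$. □

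COROLLARY 4.1.2. *Let $E/F$ be a quadratic extension in which some real place becomes complex, and let $n\ge2$. The quasi-split group $\mathrm{SU}(n)$ attached to $E/F$ has bounded cuspidal multiplicities if and only if $n=2$.*

*Proof.* For $n=2$ the group is $\mathrm{SL}(2)$, which has multiplicity one by [Ra, Theorem 4.1.1]. For $n\geq3$, condition $(*)$ holds for every prime divisor of $n$, and Theorem U applies. □

4.2. *A dichotomy for* $\mathrm{SU}(3)$. We now show that, for Hermitian spaces of dimension three, condition $(*)$ is also necessary.

THEOREM 4.2.1. *Let $E/F$ be a quadratic extension of number fields, and let $V$ be a nondegenerate Hermitian space of dimension three over $E$. The cuspidal multiplicities of $G=\mathrm{SU}(V)$ are bounded if and only if $\sqrt{-3}\in F$.*

If $\sqrt{-3}\notin F$, they are unbounded by Theorem U. So assume from now on that $\sqrt{-3}\in F$. Then $F$ is totally complex. Hence $V$ is isotropic, the group $U=\mathrm{U}(V)$ is quasi-split, and every archimedean place splits in $E$.

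Let $T=\mathrm{U}(1)$, and view characters of $T$ as characters of $U$ through the determinant. For a character $\chi$ of $T(F)\backslash T(\mathbb{A})$, put $\chi_E(z)=\chi(z/\bar z)$. By Hilbert's Theorem 90, the $\chi_E$ are exactly the idele class characters of $E$ which are trivial on $\mathbb{A}^*$.

We will use two known results.

THEOREM 4.2.2 (Rogawski [Ro, §13.3]; see also [M]). *Every cuspidal representation $\pi$ of $U(\mathbb{A})$ occurs with multiplicity one. It has a base change $\pi_E$, which is a conjugate self-dual isobaric automorphic representation of $\mathrm{GL}(3,\mathbb{A}_E)$ with the following properties.*

1. *It is the unramified base change of $\pi$ at almost all places.*
2. *If $v$ splits in $E$ and $w\mid v$, then $\pi_v\simeq(\pi_E)_w$ under $U(F_v)\simeq\mathrm{GL}(3,E_w)$.*
3. *If $\pi$ has central character $\nu$, then $\pi_E$ has central character $\nu_E$.*

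By strong multiplicity one ([JS]), we have $(\pi\otimes\chi)_E\simeq\pi_E\otimes\chi_E$.

THEOREM 4.2.3 (Takanashi [Ta, Cor. 1.1]). *Let $\Pi$ be a unitary cuspidal representation of $\mathrm{GL}(3,\mathbb{A}_E)$. The cuspidal representations which are locally twists of $\Pi$ at almost all places fall into at most two classes under twisting by idele class characters.*

Fix a cuspidal representation $\sigma$ of $G(\mathbb{A})$. An irreducible representation $\pi_v$ of $U(F_v)$ restricts to $G(F_v)$ as a finite direct sum of irreducibles. Write $[\pi_v:\sigma_v]$ for the multiplicity of $\sigma_v$ in it, and $[\pi:\sigma]$ for the global analog, which is at most the product of the local numbers. Let $\mathcal P$ be the set of cuspidal representations $\pi$ of $U(\mathbb{A})$ with $[\pi:\sigma]>0$. It is stable under twisting by the characters $\chi$.

The first step is a form of the restriction argument of [LL] and [HS].

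LEMMA 4.2.4. *We have $m(\sigma)\le\sum_\pi[\pi:\sigma]$, where $\pi$ runs over representatives of $\mathcal P$ modulo twisting.*

*Proof.* Write the $\sigma$-isotypic space of cusp forms as $\sigma\otimes M$. Given a cuspidal $\pi$, restrict its smooth forms to $G(\mathbb{A})$ and project them to $\sigma\otimes M$. The closure of the image is $\sigma\otimes M_\pi$ for a subspace $M_\pi$ of dimension at most $[\pi:\sigma]$. This subspace does not change when $\pi$ is twisted. So it is enough to show that the $M_\pi$ span $M$.

If they do not, there is a nonzero cusp form $h$ on $G$ which is orthogonal to the restriction of every smooth form $\phi$ in every cuspidal $\pi$. An anisotropic line in $V$ gives a homomorphic section $s:T\to U$ of the determinant. For $\beta\in C_c^\infty(T(\mathbb{A}))$, define

$$\Phi(g\,s(a))=\sum_{b\in T(F)}\beta(ba)\,h\big(s(b)\,g\,s(b)^{-1}\big),\qquad g\in G(\mathbb{A}),\ a\in T(\mathbb{A}).$$

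This is a bounded, continuous, cuspidal function on $U(F)\backslash U(\mathbb{A})$, a space of finite volume. Unfolding gives

$$\langle\Phi,\phi\rangle=\int_{T(\mathbb{A})}\beta(a)\int_{G(F)\backslash G(\mathbb{A})}h(g)\,\overline{\phi(g\,s(a))}\,dg\,da=0$$

for all such $\phi$. Hence $\Phi=0$. But if $\beta(1)=1$ and $\beta$ vanishes on the rest of $T(F)$, then $\Phi$ restricts to $h$. This is a contradiction. □

LEMMA 4.2.5. *The base changes of the members of $\mathcal P$ fall into at most $342$ classes under twisting by the characters $\chi_E$.*

*Proof.* Let $\pi,\pi'\in\mathcal P$. At every place, $\pi_v$ and $\pi'_v$ share the constituent $\sigma_v$, so $\pi'_v\simeq\pi_v\otimes\chi_v$ for a character $\chi_v$ of $T(F_v)$. At almost all $v$, both representations are unramified. The Iwasawa decomposition then shows that the $G(\mathcal O_v)$-fixed vectors of $\pi_v$ form a single line, and so $\chi_v$ is unramified. Consequently, the Satake classes of $\pi_E$ and $\pi'_E$ differ by a scalar at almost all places of $E$.

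We first count classes under twisting by *all* idele class characters of $E$, unitary or not. The cuspidal $\pi_E$ form at most two classes, by Theorem 4.2.3. A noncuspidal $\pi_E$ has a character as an isobaric summand, so it has a twist of the form $1\boxplus\Pi_1$, with $\Pi_1$ isobaric on $\mathrm{GL}(2)$. By [GJ], we can form the isobaric representation

$$\Xi=1\boxplus1\boxplus\Pi_1\boxplus\Pi_1^\vee\boxplus\mathrm{Ad}(\Pi_1)$$

of $\mathrm{GL}(9,\mathbb{A}_E)$. Its Satake class at almost every $w$ is $A_w\otimes A_w^{-1}$, where $A_w$ is that of $\pi_E$. By [JS], $\Xi$ is therefore independent of $\pi$. Since $\Pi_1$ is an isobaric summand of $\Xi$ of degree two, there are at most $\binom92=36$ possibilities for it. This gives at most $38$ classes in all.

It remains to see that each of these contains at most $9$ classes under the $\chi_E$. Put $\Pi=\pi_E$, and let $X$ be its group of self-twists. We claim that $|X|\le9$. If $\Pi$ is not cuspidal, a self-twist permutes the characters occurring in $\Pi$, so $|X|\le3$. If $\Pi$ is cuspidal and $X\neq1$, then by [AC] it is automorphically induced from a character $\mu$ of a cyclic cubic extension $L/E$. Any $\xi\in X$ then satisfies $\xi\circ N_{L/E}=\mu^g/\mu$ for some $g\in\mathrm{Gal}(L/E)$, and the claim follows.

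Now suppose that $\pi'_E\simeq\Pi\otimes\lambda$, and let $\lambda_0$ be the restriction of $\lambda$ to $\mathbb{A}^*$. Comparing central characters gives $\lambda_0^3=1$. Conjugate self-duality of both representations gives $\lambda_0\circ N_{E/F}\in X$. Composition with $N_{E/F}$ is injective on characters of order dividing $3$, so there are at most $9$ possibilities for $\lambda_0$. Finally, $\lambda_0$ determines $\lambda$ up to a character $\chi_E$. □

*Proof of Theorem* 4.2.1. By Lemma 4.2.5, we can choose the representatives in Lemma 4.2.4 so that their base changes lie in a set of at most $342$ elements. Fix one such element $\Pi$, and consider the $\pi\in\mathcal P$ with $\pi_E\simeq\Pi$. By Theorem 4.2.2, they all have the same central character $\nu$, and the same component at every split place. At a split place we have $[\pi_v:\sigma_v]\le1$, since restriction from $\mathrm{GL}(3)$ to $\mathrm{SL}(3)$ is multiplicity free ([Tad]; at complex places it is irreducible).

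Let $v$ be nonsplit, and let $Z_v$ be the center of $U(F_v)$. The normal subgroup $Z_vG(F_v)$ has index

$$i_v=[T(F_v):T(F_v)^3]$$

in $U(F_v)$. The representation induced from $\nu_v\sigma_v$ on this subgroup has length at most $i_v$. So Frobenius reciprocity gives

$$\sum_{\pi_v}[\pi_v:\sigma_v]\le i_v ,$$

where the sum is over all irreducible $\pi_v$ with central character $\nu_v$.

Here the hypothesis $\sqrt{-3}\in F$ enters decisively. A primitive cube root of unity $\zeta$ lies in $F$, so its norm from $E_v$ is $\zeta^2\neq1$. Thus $T(F_v)$ has no element of order $3$. This group is the product of a finite group and a pro-$p$ group, where $p$ is the residual characteristic. Hence $i_v=1$ unless $v\mid3$. Altogether,

$$m(\sigma)\le342\prod_{v\mid3,\ v\text{ nonsplit}}i_v ,$$

and the right side does not depend on $\sigma$. □
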